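\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Wind}{\mathrm{Wind}}
\newcommand{\Act}{\mathcal{A}}

\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Spectral non-recurrence on the two-sphere]{Spectral non-recurrence on the two-sphere via braid stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which Hamiltonian diffeomorphisms of the two-sphere have iterates that accumulate at the identity in the spectral norm $\gamma$. If $\phi$ has infinite order and at least three periodic points, we prove that there is $\delta>0$ such that
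\[
\gamma(\phi^k)\ge\delta\qquad\text{for all }k\ge1 .
\]
The same bound follows for Hofer's norm. Thus the $\gamma$-recurrent maps are exactly the periodic maps and the pseudo-rotations. This answers a question of Alizadeh and Shelukhin and settles the $\gamma$-rigidity problem on the last closed surface for which it was open. The proof rests on a braid stability theorem in which two of the strands are disks. Its stability radius is an area, and so does not shrink under iteration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article asks when the iterates of a Hamiltonian diffeomorphism of the sphere can return close to the identity in the spectral norm. We show that this happens only for maps of finite order and for pseudo-rotations. We begin with the terminology needed to state the result.

Let $\omega$ be an area form on $S^2$ of total area $1$. A Hamiltonian $H:S^1\times S^2\to\R$, where $S^1=\R/\Z$, determines a vector field by $\iota_{X_{H_t}}\omega=-dH_t$, with flow $\phi^t_H$. The time-one maps form the group $\Ham(S^2)$, which consists of all smooth diffeomorphisms preserving $\omega$. Floer homology with $\Z_2$ coefficients assigns to $H$ the spectral invariant $c(H)$ of the fundamental class. Put $\gamma(H)=c(H)+c(\overline H)$, where $\overline H$ generates $(\phi_H^t)^{-1}$. The \textbf{spectral norm} $\gamma(\phi)$ is the infimum of $\gamma(H)$ over all $H$ with $\phi^1_H=\phi$. It is a conjugation invariant norm, bounded above by Hofer's norm.

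We call $\phi$ \textbf{$\gamma$-recurrent} if $\liminf_{k\to\infty}\gamma(\phi^k)=0$. Maps of finite order are $\gamma$-recurrent. By a theorem of Ginzburg and G\"urel \cite{GG}, so are the \textbf{pseudo-rotations}, that is, the maps with exactly two periodic points. Our main result says that there are no other examples.

\begin{TheoremX}\label{thmA}
Let $\phi\in\Ham(S^2)$ have infinite order and at least three periodic points. Then there is $\delta>0$ such that
\[
\gamma(\phi^k)\ge\delta\qquad\text{for every }k\ge1.
\]
In particular, the Hofer norm of every $\phi^k$ with $k\geq 1$ is at least $\delta$.
\end{TheoremX}

\begin{rem}
No non-degeneracy is assumed. When $\phi$ has positive topological entropy, Theorem~\ref{thmA} is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG}, and we use their result. The new case is that of zero entropy, which is posed as a question in the introduction of \cite{AS}.
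\end{rem}

Every element of $\Ham(S^2)$ has at least two fixed points. On closed surfaces of positive genus, Alizadeh and Shelukhin proved that only the identity is $\gamma$-recurrent \cite[Theorem A]{AS}. Together with \cite{GG}, we obtain a complete classification for closed surfaces.

\begin{cor}
Let $\phi$ be a Hamiltonian diffeomorphism of a closed connected symplectic surface $\Sigma$, different from the identity. Then $\phi$ is $\gamma$-recurrent if and only if $\Sigma$ is a sphere and $\phi$ has finite order or is a pseudo-rotation.
\end{cor}

For Hofer's norm we obtain only the ``only if'' part. We do not address whether every pseudo-rotation is Hofer-recurrent.

\subsection{Braids with thick strands}

Our starting point is the braid stability theorem of Alves, Meiwes and Sohn \cite{AMS}. It states that the braid traced by finitely many freely homotopic non-degenerate fixed points survives every non-degenerate perturbation that is small in Connery-Grigg's variant \cite{CG} of the spectral distance. Two mechanisms are combined there. Following Kislev and Shelukhin \cite{KS}, multiplication by a cycle representing the fundamental class replaces the continuation map, and its action shift is only a spectral invariant. Positivity of intersections then keeps the strands from crossing one another.

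This suggests a proof of Theorem~\ref{thmA}: if periodic orbits of $\phi$ link each other, they link more and more under iteration, so $\phi^k$ should stay away from the identity. The difficulty is that the stability radius in \cite{AMS} is an action gap. It needs non-degenerate orbits, and we have no control on it as $k$ grows. We therefore use regions of definite area as strands.

Let $A\subset S^2$ be an open annulus, possibly with wild frontier. Suppose that $\psi\in\Ham(S^2)$ preserves $A$ and each of the two components of $S^2\setminus A$. Let $\widetilde A$ be the universal cover of $A$, let $T$ generate its deck group, and let $\widetilde\psi$ be a lift of $\psi|_A$. For a closed disk $B\subset A$ with a lift $\widetilde B$, define the set of \textbf{return windings}
\[
\Wind(B,\widetilde\psi)=\{j\in\Z:\ \widetilde\psi(\widetilde B)\cap T^j\widetilde B\ne\emptyset\}.
\]
It does not depend on $\widetilde B$, because $\widetilde\psi$ commutes with $T$. Changing $\widetilde\psi$ translates all these sets by the same integer. Closed disks are always assumed to be smoothly embedded.

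\begin{TheoremX}\label{thmB}
Let $A$ and $\psi$ be as above, and suppose that each component of $S^2\setminus A$ contains a closed disk of area $a$. Let $B_0,B_1\subset A$ be closed disks of area $a$. If $\gamma(\psi)<a/18$, then
\[
\Wind(B_0,\widetilde\psi)\cap\Wind(B_1,\widetilde\psi)\neq\emptyset .
\]
\end{TheoremX}

\begin{rem}
The linear dependence on $a$ is optimal. For $a<1/4$, rotate a disk of area slightly larger than $2a$ by one full turn, and cut the rotation off in a thin collar. The resulting map satisfies the hypotheses on $A$ with disjoint sets of return windings, and its Hofer norm is at most slightly larger than $2a$. It is the identity outside a set of arbitrarily small area, so Theorem~\ref{thmB} cannot be obtained by displacing a large disk.
\end{rem}

The bound in Theorem~\ref{thmB} involves only areas, so it applies to all iterates at once. For $\phi$ of zero entropy, the structure theory of Franks and Handel \cite{FH} provides an annulus and two disks whose return windings grow at different rates. This gives Theorem~\ref{thmA}.

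The Floer theoretic input is the following stability result.

\begin{TheoremX}\label{thmC}
Let $D_-,D_+\subset S^2$ be disjoint closed disks of area $a$, and let $\mathbb A$ be the closed annulus between them. Let $H^\sigma$, $\sigma\in[0,1]$, be Hamiltonians that vanish on $D_-\cup D_+$ and depend continuously on $\sigma$ in the uniform norm. Assume that $H^0=0$ and that
\[
|c(H^\sigma)|<a/3,\qquad \gamma(H^\sigma)<a/3\qquad\text{for all }\sigma .
\]
Then $c(H^1)$ is the action of a $1$-periodic orbit of $H^1$ that lies in $\mathbb A$ and is capped by a disk in $\mathbb A$.
\end{TheoremX}

In other words, the braid formed by the two disks and an orbit carrying the spectral invariant remains trivial. A Floer cylinder that crosses one of the disks has energy at least about $a$, and this takes the place of the action gap.

The map $\psi$ in Theorem~\ref{thmB} need not fix any disk, so Theorem~\ref{thmC} does not apply to it directly. Let $f^\lambda$ be the flow of a bump function in $B_0$, and let $g$ be supported in $A$ with $g(B_0)=B_1$. We consider
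\[
\Theta=f^\lambda\circ(g^{-1}\psi g)\circ f^\mu\circ\psi^{-1}.
\]
This map is supported in $A$, and its spectral invariant equals $\lambda+\mu$ up to an error $\gamma(\psi)$. The invariant thus responds to both bumps, which forces an unlinked orbit to pass through both of them. Such an orbit consists of a return of $\psi$ to $B_0$ and a return of $\psi$ to $B_1$ with equal windings.

\subsection{Related developments}

The question of recurrence in Hofer's metric goes back to Polterovich \cite{Pol}. Its spectral version, the $\gamma$-rigidity problem, was raised in \cite{CGG}, where non-recurrence is proved for $C^\infty$-generic maps. Recurrence of surface homeomorphisms in the $C^0$-topology was studied by Kolev and P\'erou\`eme \cite{KP}.

The closest work is \cite{AS}. Besides positive genus, it treats non-affine functions of the moment map on monotone toric manifolds, which include rotationally symmetric flows on $S^2$. The idea of attacking the zero entropy case through the invariant annuli of \cite{FH} is taken from that paper. There the annuli are approximated by smooth ones and the actions of Lagrangian chords are compared. We compare homotopy classes instead, and need no approximation of the annulus.

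Braid stability was discovered by Alves and Meiwes \cite{AM} for Hofer's metric, and extended by Hutchings \cite{Hut} and Grunder \cite{Gru}. Three further ingredients of our proof have well-known sources. The use of commutators to localize a conjugation invariant norm goes back to Eliashberg and Polterovich \cite{EP}. Floer homology in action windows shorter than an energy threshold is due to Chekanov \cite{Che}; see \cite{GT} for related locality results in the aspherical case. Forcing an orbit through a bump by means of spectral invariants is the method of Irie \cite{Irie}.

\section{Background}

\subsection{Hamiltonian Floer homology on the sphere}\label{sec:floer}

We refer to \cite[Chapter 12]{MS} for the constructions recalled here. A \textbf{capped orbit} of $H$ is a $1$-periodic orbit $x$ together with a disk $w$ bounded by $x$. Two cappings are identified if they form a sphere of degree zero. The action is
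\[
\Act_H(x,w)=\int_0^1H_t(x(t))\,dt-\int w^*\omega .
\]
The set $\Spec(H)$ of all actions is closed and has measure zero.

For non-degenerate $H$, the capped orbits form a basis of the complex $\CF_*(H)$ over $\Z_2$. We normalize the Conley--Zehnder index so that it equals the Morse index for constantly capped critical points of a $C^2$-small Morse function. Each $\CF_k(H)$ is finite dimensional, and $\HF_2(H)\cong\Z_2$ is generated by the fundamental class.

The differential and the continuation maps count solutions $u:\R\times S^1\to S^2$ of
\begin{equation}\label{eq:floer}
\partial_su+J_{s,t}(u)\big(\partial_tu-X_{H_{s,t}}(u)\big)=0 .
\end{equation}
If $u$ runs from an orbit $x$ of $H_-$ to an orbit $y$ of $H_+$, its energy is
\begin{equation}\label{eq:energy}
E(u):=\int|\partial_su|^2\,ds\,dt=\Act_{H_-}(x,w)-\Act_{H_+}(y,w\#u)+\int(\partial_sH_{s,t})(u)\,ds\,dt .
\end{equation}

A \textbf{window} is an interval $I=(\alpha,\beta]$. We write $\HF^I(H)$ for the homology of the quotient complex $\CF^I(H)=\CF^{\le\beta}(H)/\CF^{\le\alpha}(H)$. If $I'=(\alpha',\beta']$ with $\alpha\le\alpha'$ and $\beta\le\beta'$, there is a natural map
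\[
\iota_H^{I,I'}:\HF^I(H)\to\HF^{I'}(H),
\]
and these maps compose in the obvious way.

If $\sup|H-K|<\delta$, a small regular perturbation of the linear homotopy defines continuation maps $\HF^I(H)\to\HF^{I+\delta}(K)$. They commute with the maps $\iota$, and continuing from $H$ to $K$ and back gives $\iota_H^{I,I+2\delta}$. By \eqref{eq:energy}, every cylinder counted by the differential of $\CF^I(H)$, or by the continuation map $\CF^I(H)\to\CF^{I+\delta}(K)$, has energy less than the length of $I$.

\subsection{The spectral norm}

For non-degenerate $H$, the number $c(H)$ is the least action level at which the generator of $\HF_2(H)$ is represented. It extends by continuity to all $H$. We use the following standard properties \cite{Sch,Oh1,Oh2}.
\begin{enumerate}
\item[(S1)] (\textbf{Spectrality}) $c(H)\in\Spec(H)$.
\item[(S2)] (\textbf{Continuity}) $|c(H)-c(K)|\le\int_0^1\max|H_t-K_t|\,dt$. The quantity $\gamma(H)$ is also continuous in the uniform norm.
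\item[(S3)] (\textbf{Group properties}) The number $c(H)-\int_0^1\!\int_{S^2}H_t\,\omega\,dt$ depends only on the element $\xi$ of the universal cover of $\Ham(S^2)$ generated by $H$. We denote it by $\widehat c(\xi)$. The function $\widehat c$ is conjugation invariant and subadditive, and $\gamma(H)=\widehat c(\xi)+\widehat c(\xi^{-1})$.
\item[(S4)] (\textbf{Normalization}) $c(H)=\max H$ if $H$ is autonomous and $C^2$-small.
\item[(S5)] (\textbf{Hofer bound}) $\gamma(H)\le\int_0^1(\max H_t-\min H_t)\,dt$.
\end{enumerate}
Since $\pi_1(\Ham(S^2))=\Z_2$, the infimum defining $\gamma(\phi)$ is attained.

For non-degenerate $H$, the filtered complex $\CF_*(H)$ has a normal form \cite{Bar}. It is a filtered direct sum of one-dimensional complexes, spanned by a cycle, and two-dimensional complexes, spanned by $e,e'$ with $de=e'$. The largest action difference between such $e$ and $e'$ is Usher's boundary depth \cite{Ush}. Multiplication by cycles representing the fundamental class gives the following bound.

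\begin{thm}[Kislev--Shelukhin \cite{KS}]\label{thm:KS}
The boundary depth of a non-degenerate Hamiltonian $H$ on $S^2$ is at most $\gamma(H)$.
\end{thm}

\begin{lem}\label{lem:rank}
Let $H$ be non-degenerate, and let $I=(\alpha,\beta]$ and $I'=(\alpha',\beta']$ satisfy $\alpha'-\alpha>\gamma(H)$ and $\beta'-\beta>\gamma(H)$. In degree $2$, the map $\iota_H^{I,I'}$ has rank $1$ if $\alpha'<c(H)\le\beta$, and rank $0$ otherwise.
\end{lem}

\begin{proof}
We examine each summand of the normal form. There is exactly one one-dimensional summand in degree $2$, and its action is $c(H)$. It contributes to the rank exactly when $c(H)\in I\cap I'$.

Consider a summand with $de=e'$. For $e$ to contribute, its action must exceed $\alpha'$, while that of $e'$ must be at most $\alpha$. For $e'$ to contribute, its action must be at most $\beta$, while that of $e$ must exceed $\beta'$. In both cases the action difference exceeds $\gamma(H)$, which Theorem~\ref{thm:KS} excludes.
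\end{proof}

\subsection{Entropy and invariant annuli}

The next result combines \cite[Theorem 3.1 and Example 3.2]{CGG} with Katok's theorem \cite{Kat}, which provides infinitely many hyperbolic periodic points.

\begin{thm}[\c{C}ineli--Ginzburg--G\"urel]\label{thm:CGG}
If $\phi\in\Ham(S^2)$ has positive topological entropy, then $\liminf_{k\to\infty}\gamma(\phi^k)>0$.
\end{thm}

For zero entropy we use the following consequence of \cite{FH}. It is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:twist}
Let $\phi\in\Ham(S^2)$ have infinite order, zero topological entropy and at least three fixed points. Then there are an integer $q\ge1$, a number $a>0$, an open annulus $A$ and closed disks $B_0,B_1\subset A$ of area $a$ with the following properties.
\begin{enumerate}
\item The map $\phi^q$ preserves $A$ and each component of $S^2\setminus A$, and each of these components contains a closed disk of area $a$.
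\item For all sufficiently large $k$, the sets of return windings of $B_0$ and $B_1$ under a lift of $\phi^{qk}$ are disjoint.
\end{enumerate}
\end{prop}

\section{Proof of the main theorems}

\subsection{Floer cylinders and polar caps}

Use cylindrical coordinates $(z,\theta)\in[0,1]\times\R/\Z$ on $S^2$, with $\omega=dz\wedge d\theta$. The function $z$ is a Morse function whose critical points are the two poles. Fix $0<a<1/2$. We call $\{z\le a\}$ and $\{z\ge1-a\}$ the \textbf{caps}, and $\{a<z<1-a\}$ the \textbf{band}.

\begin{defn}
For small $\varepsilon>0$, a Hamiltonian is \textbf{$\varepsilon$-admissible} if it equals $\varepsilon z$ on both caps.
\end{defn}

The flow of such a Hamiltonian rotates the caps through the fraction $\varepsilon$ of a full turn. Hence each of its $1$-periodic orbits is a pole or lies in the band. In particular the orbit avoids the connected open sets
\[
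O_-=\{0<z<a\},\qquad O_+=\{1-a<z<1\}.
\]
A capped orbit $(x,w)$ therefore has integer degrees $n_\pm(x,w)$, defined as the degrees of $w$ over $O_\pm$. We call $(x,w)$ \textbf{neutral} if $n_-=n_+=0$, and \textbf{charged} otherwise.

If $x$ lies in the band, then $n_--n_+$ is, up to sign, its winding number around the band. Recapping adds the same integer to $n_-$ and $n_+$. So a neutral capped orbit is either a pole with its constant capping, or an orbit in the band capped by a disk in the band.

\begin{lem}\label{lem:cross}
Let $u$ be a finite energy solution of \eqref{eq:floer} from $x$ to $y$, where all the Hamiltonians $H_s$ are $\varepsilon$-admissible. If $E(u)<(1-\varepsilon)a$, then $n_\pm(y,w\#u)=n_\pm(x,w)$ for every capping $w$ of $x$.
\end{lem}

\begin{proof}
We treat $n_-$; the argument for $n_+$ is the same. Let $N=n_-(y,w\#u)-n_-(x,w)$. Take a smooth function $\chi:[0,1]\to[0,1]$ supported in $(0,a)$. Put $P(z)=\int_0^z\chi$ and $m=P(1)$. The form $\chi(z)\,\omega$ is supported in $O_-$ and has integral $m$, so its pullback by $u$ has integral $Nm$.

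Equation \eqref{eq:floer} gives
\[
\omega(\partial_su,\partial_tu)=|\partial_su|^2+dH_{s,t}(\partial_su).
\]
On the support of $\chi(z)$ we have $H_{s,t}=\varepsilon z$. Consequently
\[
Nm=\int\chi(z(u))\,|\partial_su|^2\,ds\,dt+\varepsilon\int_0^1\Big(P(z(y(t)))-P(z(x(t)))\Big)dt .
\]
The first term lies in $[0,E(u)]$, and the second has absolute value at most $\varepsilon m$. Letting $m$ tend to $a$, we find $(|N|-\varepsilon)a\le E(u)$. Hence $N=0$.
\end{proof}

The identity above also shows that $N\ge0$ whatever the energy. This is positivity of intersections with a thick strand, and the lemma says that each intersection costs energy at least $(1-\varepsilon)a$.

Admissibility is compatible with transversality. Take all almost complex structures equal to the standard one on the caps. A finite energy solution that stays in one cap has both ends at the pole and has zero area. It is therefore constant, and it is regular. Every other solution meets the band, so regular data can be obtained by perturbing over the band only.

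\begin{cor}\label{cor:split}
Let $H$ be non-degenerate and $\varepsilon$-admissible. For every window $I$ of length less than $(1-\varepsilon)a$ there is a splitting
\[
\HF^I(H)=\HF^I_{\mathrm{neu}}(H)\oplus\HF^I_{\mathrm{ch}}(H),
\]
induced by the neutral and the charged generators. For such windows, the maps $\iota_H^{I,I'}$ and the continuation maps of Section~\ref{sec:floer} between $\varepsilon$-admissible Hamiltonians preserve this splitting.
\end{cor}

\begin{proof}
All cylinders counted by the differentials and the continuation maps have energy less than the length of $I$, so Lemma~\ref{lem:cross} applies to them. The chain map inducing $\iota_H^{I,I'}$ sends each generator to itself or to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

After conjugating by an element of $\Ham(S^2)$, we may assume that $D_\pm$ are the caps. By compactness and (S2), there are $r<a/3$ and $\delta>0$ such that
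\begin{equation}\label{eq:bounds}
|c(H^\sigma)|<r-\delta,\qquad\gamma(H^\sigma)<r\qquad\text{for all }\sigma .
\end{equation}
Choose $0=\sigma_0<\dots<\sigma_\ell=1$ with $\sup|H^{\sigma_{i+1}}-H^{\sigma_i}|<\delta$ for all $i$.

Let $\varepsilon>0$ be small, and in particular such that $3r<(1-\varepsilon)a$. The Hamiltonian $H^{\sigma_i}+\varepsilon z$ is $\varepsilon$-admissible. Apart from the poles, which are non-degenerate, its orbits lie in a compact subset of the band. A $C^\infty$-small perturbation supported in the band thus gives a non-degenerate $\varepsilon$-admissible Hamiltonian $K_i$. We take $K_0=\varepsilon z$. If $\varepsilon$ and the perturbations are small enough, every $K_i$ satisfies \eqref{eq:bounds}, and $\sup|K_{i+1}-K_i|<\delta$.

Put $I=(-2r,r]$. All windows used below have length at most $3r$, so Corollary~\ref{cor:split} applies to them. All homology groups are taken in degree $2$.

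\medskip
\noindent\textit{Step 1: the charged part of $\iota_{K_i}^{I,I+r}$ vanishes for every $i$.}

The only orbits of $K_0$ are the poles. Their non-constant cappings have actions outside $(-2r,2r]$, since $r<1/6$. So the claim holds for $i=0$.

Assume it holds for $i$, and write $K=K_{i+1}$. The map $\iota_K^{I-\delta,\,I+r+\delta}$ equals the composition
\[
\HF^{I-\delta}(K)\to\HF^{I}(K_i)\xrightarrow{\ \iota\ }\HF^{I+r}(K_i)\to\HF^{I+r+\delta}(K),
\]
where the outer arrows are continuation maps. All three arrows preserve the splitting, so the charged part of $\iota_K^{I-\delta,\,I+r+\delta}$ vanishes. By Lemma~\ref{lem:rank} and \eqref{eq:bounds}, this map has rank $1$. Hence its neutral part is non-zero.

This map also factors through $\iota_K^{I,I+r}$, whose neutral part must therefore be non-zero as well. But $\iota_K^{I,I+r}$ has total rank $1$, again by Lemma~\ref{lem:rank}. So its charged part vanishes, which completes the induction.

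\medskip
\noindent\textit{Step 2: $c(K_\ell)$ is the action of a neutral capped orbit.}

For $-r<\beta\le r$ consider the map
\[
\iota_\beta:\HF^{(-2r,\beta]}(K_\ell)\to\HF^{I+r}(K_\ell).
\]
It factors through $\iota_{K_\ell}^{I,I+r}$, so its charged part vanishes by Step 1. By Lemma~\ref{lem:rank}, it has rank $0$ for $\beta<c(K_\ell)$ and rank $1$ for $\beta=c(K_\ell)$. The neutral part of $\CF^{(-2r,\beta]}(K_\ell)$ must therefore change at $\beta=c(K_\ell)$. This means that there is a neutral generator with exactly that action.

\medskip
\noindent\textit{Step 3: passing to the limit.}

Let $\varepsilon$ and the perturbations tend to zero along a sequence. Then $K_\ell\to H^1$ smoothly and $c(K_\ell)\to c(H^1)$.

If the orbit found in Step 2 is a pole infinitely often, then $c(H^1)=0$. This is the action of a constant orbit on $\partial\mathbb A$ with its constant capping.

Otherwise the orbits are eventually contractible in $\mathbb A$ and capped in $\mathbb A$. Their actions are $\int K_\ell(t,x(t))\,dt-\int x^*\vartheta$, where $\vartheta$ is a primitive of $\omega$ on $\mathbb A$. A subsequence converges in $C^1$ to an orbit of $H^1$ in $\mathbb A$. This orbit is contractible in $\mathbb A$, and with a capping in $\mathbb A$ its action is $c(H^1)$. \qed

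\subsection{Proof of Theorem \ref{thmB}}

Write $\gamma_0=\gamma(\psi)<a/18$. Choose $h>0$ such that
\begin{equation}\label{eq:h}
h>2\gamma_0,\qquad 2h+2\gamma_0<a/3 .
\end{equation}
Let $D_\pm$ be closed disks of area $a$, one in each component of $S^2\setminus A$, and let $\mathbb A$ be the closed annulus between them. Since $A$ separates $D_-$ from $D_+$, the inclusion $A\subset\mathbb A$ induces an isomorphism of fundamental groups.

By Moser's argument, closed disks of equal area in a connected surface are related by a compactly supported Hamiltonian isotopy. We fix a Hamiltonian $G_t$, $t\in[0,1]$, with compact support in $A$, whose flow $g_t$ satisfies $g_1(B_0)=B_1$.

\medskip
\noindent\textit{Step 1: a bump function.}

Identify $B_0$ symplectically with a round disk, and let $\varrho\in[0,a]$ be the area enclosed by the concentric circles. Choose a non-increasing function $F=F(\varrho)$ that equals $1$ near $0$, vanishes near $a$, has no critical values other than $0$ and $1$, and satisfies $|F'|<2/a$. Extend $F$ by zero, and let $f^\tau$ be its flow.

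For $0<\tau\le a/3$, every non-constant trajectory of $\tau F$ makes less than one turn in unit time. So $\Spec(\tau F)=\{0,\tau\}+\Z$. By (S4) we have $c(\tau F)=\tau$ for small $\tau$. Then (S1), (S2) and (S5) give
\begin{equation}\label{eq:bump}
c(\tau F)=\tau,\qquad\gamma(\tau F)\le\tau\qquad\text{for }0\le\tau\le a/3 .
\end{equation}

\medskip
\noindent\textit{Step 2: a family supported in $A$.}

For $\sigma\in[0,1]$ and $\lambda,\mu\in[0,h]$, let $H^{\sigma,\lambda,\mu}$ be the concatenation of the following four Hamiltonians, in this order:
\[
\mu F\circ\psi^{-1},\qquad \sigma G_{\sigma t}\circ\psi^{-1},\qquad -\sigma G_{\sigma(1-t)},\qquad \lambda F .
\]
We use one fixed reparametrization of time to make the concatenation smooth and periodic. Since $\psi(A)=A$, all these Hamiltonians have compact support in $A$. In particular $H^{\sigma,\lambda,\mu}$ vanishes on $D_-\cup D_+$. Also $H^{0,0,0}=0$. The time-one map is
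\[
f^\lambda\circ g_\sigma^{-1}\circ(\psi g_\sigma\psi^{-1})\circ(\psi f^\mu\psi^{-1})
=f^\lambda\,(g_\sigma^{-1}\psi g_\sigma)\,f^\mu\,\psi^{-1}.
\]

Let $\widehat\psi$ be a lift of $\psi$ to the universal cover of $\Ham(S^2)$ with $\widehat c(\widehat\psi)+\widehat c(\widehat\psi^{-1})=\gamma_0$. Denote by $\widehat f^{\,\tau}$ and $\widehat g_\sigma$ the lifts given by the flows. Then $H^{\sigma,\lambda,\mu}$ generates the element
\[
\widehat f^{\,\lambda+\mu}\,\xi,\qquad\text{where}\quad
\xi=(\widehat g_\sigma\widehat f^{\,\mu})^{-1}\,\widehat\psi\,(\widehat g_\sigma\widehat f^{\,\mu})\,\widehat\psi^{-1}.
\]
By (S3), both $\widehat c(\xi)$ and $\widehat c(\xi^{-1})$ are at most $\gamma_0$. The integrals of the second and third Hamiltonians over $[0,1]\times S^2$ cancel, so $H^{\sigma,\lambda,\mu}$ has the same integral as $(\lambda+\mu)F$. Using (S3) and \eqref{eq:bump} we obtain
\begin{equation}\label{eq:family}
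\big|c(H^{\sigma,\lambda,\mu})-(\lambda+\mu)\big|\le\gamma_0,\qquad
\gamma(H^{\sigma,\lambda,\mu})\le\lambda+\mu+2\gamma_0 .
\end{equation}

By \eqref{eq:h} and \eqref{eq:family}, Theorem~\ref{thmC} applies to the path $\sigma\mapsto H^{\sigma,\sigma\lambda,\sigma\mu}$. Hence, for every $(\lambda,\mu)\in[0,h]^2$, the number
\[
C(\lambda,\mu):=c(H^{1,\lambda,\mu})
\]
is the action of an orbit $x_{\lambda,\mu}$ of $H^{1,\lambda,\mu}$ that is contractible in $\mathbb A$.

\medskip
\noindent\textit{Step 3: for some $(\lambda,\mu)$, the point $x_{\lambda,\mu}(0)$ lies in $B_0\cap\psi(B_0)$.}

Suppose not. If $x_{\lambda,\mu}(0)\notin B_0$, then during the fourth stage the orbit rests at a point outside the support of $F$. It is then also an orbit of $H^{1,0,\mu}$, with the same action. If $x_{\lambda,\mu}(0)\notin\psi(B_0)$, the same reasoning for the first stage shows that it is an orbit of $H^{1,\lambda,0}$, with the same action. So the square $[0,h]^2$ is covered by the two sets
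\begin{align*}
E_1&=\{(\lambda,\mu):C(\lambda,\mu)\in\Spec(H^{1,0,\mu})\},\\
E_2&=\{(\lambda,\mu):C(\lambda,\mu)\in\Spec(H^{1,\lambda,0})\}.
\end{align*}
Both sets are closed, because limits of orbits are orbits and recapping changes actions by integers.

By (S2), the function $C$ is $1$-Lipschitz in each variable. For fixed $\mu$, the function $C(\cdot,\mu)$ maps the corresponding slice of $E_1$ into a set of measure zero. A Lipschitz function of one variable has vanishing derivative almost everywhere on the preimage of a null set. By Fubini's theorem, $\partial_\lambda C=0$ almost everywhere on $E_1$. In the same way, $\partial_\mu C=0$ almost everywhere on $E_2$. Therefore
\[
\partial_\lambda C+\partial_\mu C\le1\qquad\text{almost everywhere on }[0,h]^2 .
\]

By Rademacher's theorem and Fubini's theorem, we may integrate this inequality along the segment from $(\eta,0)$ to $(h,h-\eta)$ for almost every $\eta\in(0,h)$. Letting $\eta\to0$ gives $C(h,h)-C(0,0)\le h$. On the other hand, \eqref{eq:family} gives $C(h,h)-C(0,0)\ge2h-2\gamma_0$. Thus $h\le2\gamma_0$, contradicting \eqref{eq:h}.

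\medskip
\noindent\textit{Step 4: reading off the windings.}

Take $(\lambda,\mu)$ as in Step 3, and put $y=x_{\lambda,\mu}(0)$. The orbit stays in $A$, because the Hamiltonian is supported there. It is contractible in $\mathbb A$, and hence in $A$.

Let $\widetilde f^\tau$ and $\widetilde g$ be the lifts of $f^\tau$ and $g_1$ to $\widetilde A$ obtained by lifting the flows. Fix a lift $\widetilde B_0$ of $B_0$, and put $\widetilde B_1=\widetilde g(\widetilde B_0)$. Let $\widetilde y\in\widetilde B_0$ be the point above $y$. Contractibility of the orbit means that
\begin{equation}\label{eq:lift}
\widetilde f^\lambda\,\widetilde g^{-1}\,\widetilde\psi\,\widetilde g\,\widetilde f^\mu\,\widetilde\psi^{-1}(\widetilde y)=\widetilde y .
\end{equation}

Since $y\in\psi(B_0)$, there is an integer $j$ with $\widetilde\psi^{-1}(\widetilde y)\in T^{-j}\widetilde B_0$. The map $\widetilde\psi$ sends this point into $\widetilde B_0$, so $j\in\Wind(B_0,\widetilde\psi)$.

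The maps $\widetilde f^\tau$ preserve every lift of $B_0$. Hence the point $v=\widetilde g\,\widetilde f^\mu\,\widetilde\psi^{-1}(\widetilde y)$ lies in $T^{-j}\widetilde B_1$. By \eqref{eq:lift},
\[
\widetilde\psi(v)=\widetilde g\,\widetilde f^{-\lambda}(\widetilde y)\in\widetilde B_1 .
\]
So $j\in\Wind(B_1,\widetilde\psi)$ as well. \qed

\subsection{Proof of Theorem \ref{thmA}}

Suppose that $\inf_{k\ge1}\gamma(\phi^k)=0$. Since $\phi$ has infinite order and $\gamma$ is a norm, there is a sequence $k_i\to\infty$ with $\gamma(\phi^{k_i})\to0$. By Theorem~\ref{thm:CGG}, the topological entropy of $\phi$ is zero.

Choose $p\ge1$ such that $\phi^p$ has at least three fixed points. The map $\phi^p$ still has infinite order and zero entropy. Let $q$, $a$, $A$, $B_0$, $B_1$ be given by Proposition~\ref{prop:twist} for $\phi^p$. For large $i$, Theorem~\ref{thmB} applied to $\psi=\phi^{pqk_i}$ yields
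\[
a/18\le\gamma(\phi^{pqk_i})\le pq\,\gamma(\phi^{k_i}).
\]
The right-hand side tends to zero, which is a contradiction. The statement on Hofer's norm follows from (S5). \qed

\appendix
\section{Twisting annuli for maps of zero entropy}\label{app}

Here we prove Proposition~\ref{prop:twist}. Consider a homeomorphism $f$ of the closed annulus $\R/\Z\times[0,1]$ that is isotopic to the identity, and a lift $\widetilde f$ to $\R\times[0,1]$. Let $d(x)$ be the change in the first coordinate of a lift of $x$ under $\widetilde f$. This is a continuous function on the annulus. The \textbf{translation number} of $x$ is
\[
\tau(x)=\lim_{n\to\infty}\frac1n\sum_{l=0}^{n-1}d(f^l(x)),
\]
when the limit exists. The \textbf{rotation number} $\rho(x)$ is its class in $\R/\Z$.

\begin{thm}[Franks--Handel {\cite[Theorems 1.2 and 1.4]{FH}}]\label{thm:FH}
Let $\phi\in\Ham(S^2)$ have infinite order, zero topological entropy and at least three fixed points. Then there is a $\phi$-invariant open annulus $U$ containing no fixed point, with the following property. The map $\phi|_U$ extends to a homeomorphism, isotopic to the identity, of a closed annulus $U_c$ with interior $U$. The rotation number of this extension exists at every point, and $\rho:U_c\to\R/\Z$ is continuous and non-constant.
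\end{thm}

In \cite{FH} the conclusion is proved for each member of a family of annuli that covers all recurrent points which are not fixed. That family is non-empty by Poincar\'e recurrence.

For the next statement, let $\widetilde f$ be a lift of a homeomorphism of the open annulus. Call a lift $\Delta$ of an open disk \textbf{positively returning} if $\widetilde f(\Delta)\cap\Delta=\emptyset$ and $\widetilde f^n(\Delta)\cap T^m\Delta\ne\emptyset$ for some $n,m>0$. Call it \textbf{negatively returning} if the same holds with $n>0$ and $m<0$.

\begin{thm}[Franks {\cite[Theorem 2.1]{Fr}}]\label{thm:Franks}
Let $f$ be a homeomorphism of the open annulus, isotopic to the identity, for which every point is non-wandering. If some lift of $f$ has both a positively and a negatively returning disk, then $f$ has a fixed point.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
Let $U$ be given by Theorem~\ref{thm:FH}, and let $\widetilde\phi$ be a lift of the extension of $\phi|_U$. Since $\phi$ preserves area, recurrent points are dense in $U$.

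\medskip
\noindent\textit{Step 1: normalizing the lift.}

Suppose that $x,x'\in U$ are recurrent and that $\tau(x')<p<\tau(x)$ for an integer $p$. The lift $T^{-p}\widetilde\phi$ has no fixed point over $U$. For this lift, small disks around lifts of $x$ and $x'$ are respectively positively and negatively returning. This contradicts Theorem~\ref{thm:Franks}. After changing the lift, we may therefore assume that
\begin{equation}\label{eq:unit}
\tau(x)\in[0,1]\qquad\text{for every recurrent }x\in U .
\end{equation}

\medskip
\noindent\textit{Step 2: an invariant open set.}

The function $\rho$ is $\phi$-invariant and constant on each boundary circle of $U_c$. Its image is connected and is not a point. So we can choose an open arc $J$ in the image whose closure avoids $0$ and the boundary values of $\rho$. We regard $J$ as a subinterval of $(0,1)$.

Let $V$ be a connected component of $\rho^{-1}(J)$. It is open, and its closure is a compact subset of $U$. Its frontier is non-empty, and $\rho$ takes values in $\partial J$ there. Hence $\rho$ is not constant on $V$. The map $\phi$ permutes the components of $\rho^{-1}(J)$ and preserves area, so $\phi^q(V)=V$ for some $q\ge1$.

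We claim that $V$ contains a loop that is not contractible in $U$. Otherwise a component $\widetilde V$ of its preimage in the universal cover projects homeomorphically onto $V$, and $\widetilde\phi^q(\widetilde V)=T^m\widetilde V$ for some integer $m$. Let $x\in V$ be recurrent for $\phi^q$, with lift $\widetilde x\in\widetilde V$. Along a subsequence, $T^{-mn}\widetilde\phi^{qn}(\widetilde x)$ converges to $\widetilde x$, so $\tau(x)=m/q$. Such points are dense in $V$, so $\rho$ is constant on $V$. This contradiction proves the claim.

\medskip
\noindent\textit{Step 3: the annulus.}

Choose a compact essential annulus in $U$ that contains $V$. Its complement in $S^2$ has two open components $\Omega_\pm$, each containing one component of $S^2\setminus U$. The loop from Step 2 separates them. They therefore lie in distinct components $K_\pm$ of $S^2\setminus V$.

Since $V$ is connected, so is the open set $A=S^2\setminus(K_-\cup K_+)$. Its complement has exactly two components, so $A$ is an open annulus. We have $V\subset A\subset U$, and $A$ is essential in $U$. The map $\phi^q$ preserves $V$ and each component of $S^2\setminus U$, so it preserves $K_-$, $K_+$ and $A$. The sets $K_\pm$ contain the open sets $\Omega_\pm$. Thus (1) holds for all sufficiently small $a$.

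\medskip
\noindent\textit{Step 4: the disks.}

Pick $x_0,x_1\in V$ with $\rho(x_0)\ne\rho(x_1)$. Choose disjoint compact intervals $I_0,I_1\subset J$ such that $\rho(x_i)$ lies in the interior of $I_i$. The set $Z_i=\rho^{-1}(I_i)$ is a compact $\phi$-invariant neighbourhood of $x_i$ in $U$. After decreasing $a$, we can choose closed disks $B_i\subset Z_i\cap V$ of area $a$.

Let $\nu$ be a $\phi$-invariant probability measure on $Z_i$. Almost every point is recurrent, so by \eqref{eq:unit} its translation number lies in $I_i$. Birkhoff's theorem then gives
\begin{equation}\label{eq:mean}
\int d\,d\nu=\int\tau\,d\nu\in I_i .
\end{equation}

The preimage of $A$ in the universal cover of $U$ is the universal cover of $A$, so $\widetilde\phi^{n}$ restricts to a lift of $\phi^n|_A$ whenever $q$ divides $n$. Suppose that (2) fails. Then for an unbounded set of multiples $n$ of $q$ there is an integer
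\[
j_n\in\Wind(B_0,\widetilde\phi^n)\cap\Wind(B_1,\widetilde\phi^n).
\]
For $i=0,1$ this gives points $y_{i,n}\in B_i$ with
\[
\sum_{l=0}^{n-1}d(\phi^l(y_{i,n}))=j_n+O(1),
\]
where the error is bounded by the horizontal width of a lift of $B_i$.

Along a subsequence, the uniform measures on these orbit segments converge to invariant probability measures on $Z_0$ and on $Z_1$. By \eqref{eq:mean}, the numbers $j_n/n$ then converge to a point of $I_0\cap I_1$. This set is empty, so (2) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} H. Alizadeh and E. Shelukhin, \emph{Invariant sets and spectral rigidity of Hamiltonian diffeomorphisms}, arXiv:2610.12279.

\bibitem{AM} M. R. R. Alves and M. Meiwes, \emph{Braid stability and the Hofer metric}, arXiv:2112.11351.

\bibitem{AMS} M. R. R. Alves, M. Meiwes and B. Sohn, \emph{Robustness of topological entropy under small area deformations}, arXiv:2608.31132.

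\bibitem{Bar} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994), 93--115.

\bibitem{Che} Yu. Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998), 213--226.

\bibitem{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, \emph{On the generic behavior of the spectral norm}, Pacific J. Math. 328 (2024).

\bibitem{CG} D. Connery-Grigg, \emph{Hamiltonian Floer theory on surfaces}, arXiv:2102.11231.

\bibitem{EP} Y. Eliashberg and L. Polterovich, \emph{Bi-invariant metrics on the group of Hamiltonian diffeomorphisms}, Internat. J. Math. 4 (1993), 727--738.

\bibitem{Fr} J. Franks, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. 128 (1988), 139--151; erratum, Ann. of Math. 164 (2006), 1097--1098.

\bibitem{FH} J. Franks and M. Handel, \emph{Entropy zero area preserving diffeomorphisms of $S^2$}, Geom. Topol. 16 (2012), 2187--2284.

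\bibitem{GT} Y. Ganor and S. Tanny, \emph{Floer theory of disjointly supported Hamiltonians on symplectically aspherical manifolds}, Algebr. Geom. Topol. 23 (2023).

\bibitem{GG} V. L. Ginzburg and B. Z. G\"urel, \emph{Hamiltonian pseudo-rotations of projective spaces}, Invent. Math. 214 (2018), 1081--1130.

\bibitem{Gru} N. Grunder, \emph{Braid stability and a Floer theory of braid isotopies}, arXiv:2609.34961.

\bibitem{Hut} M. Hutchings, \emph{Braid stability for periodic orbits of area-preserving surface diffeomorphisms}, arXiv:2303.07133.

\bibitem{Irie} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015), 357--363.

\bibitem{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{KS} A. Kislev and E. Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. 25 (2021), 3257--3350.

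\bibitem{KP} B. Kolev and M.-C. P\'erou\`eme, \emph{Recurrent surface homeomorphisms}, Math. Proc. Cambridge Philos. Soc. 124 (1998), 161--168.

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{Oh1} Y.-G. Oh, \emph{Construction of spectral invariants of Hamiltonian paths on closed symplectic manifolds}, in: The breadth of symplectic and Poisson geometry, Birkh\"auser, 2005, 525--570.

\bibitem{Oh2} Y.-G. Oh, \emph{Spectral invariants, analysis of the Floer moduli space, and geometry of the Hamiltonian diffeomorphism group}, Duke Math. J. 130 (2005), 199--295.

\bibitem{Pol} L. Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. 150 (2002), 655--686.

\bibitem{Sch} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. 193 (2000), 419--461.

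\bibitem{Ush} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 57--128.

\end{thebibliography}

\end{document}
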